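\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}

\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Matroid parity without a representation]{Matroid parity without a representation, and orientations with parity constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lov\'asz's algorithm solves the parity problem for a linear matroid in polynomial time once a representing matrix is supplied, whereas an arbitrary matroid requires exponentially many independence queries. We prove that the matrix is not needed. A single deterministic polynomial-time algorithm, using only an independence oracle, solves the parity problem for every matroid that is representable over some field. The result extends to linear delta-matroids, and it gives deterministic algorithms for count matroids, among them the generic rigidity matroid of the plane.

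We also use this algorithm to settle a problem left open by Frank and Kir\'aly. Given a graph, an integer $k$ and a parity for each vertex, one can decide in polynomial time whether there is a $k$-edge-connected orientation whose in-degrees have these parities, and find one if there is.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Parity problems for linear matroids}

This paper is about the information that is needed to solve the matroid parity problem. The elements of a matroid are grouped into pairs, and we look for an independent set made up of as many pairs as possible. Matchings of graphs, common independent sets of two matroids and spanning trees of 3-uniform hypergraphs can all be described in this way.

The last of these examples was studied by Goodall and de Mier~\cite{GdM11}. They use the Pfaffian of Masbaum and Vaintrob~\cite{MV02} to treat spanning trees as one treats perfect matchings. To certify that the trees cannot all be given the same sign, they attach a vector to each tree and observe that, although there may be exponentially many trees, polynomially many of the vectors span the rest. A similar observation holds for the near-solutions of an arbitrary parity problem, with vectors of Pfaffians in place of their incidence vectors.

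Two classical results describe the complexity of matroid parity. If the matroid is given by an independence oracle then exponentially many queries may be needed, as shown by Lov\'asz~\cite{L81} and by Jensen and Korte~\cite{JK82}. If it is given by a matrix then there is a polynomial-time algorithm, also due to Lov\'asz~\cite{L81}. Faster algorithms were found by Gabow and Stallmann~\cite{GS86}, by Cheung, Lau and Leung~\cite{CLL14} using randomization, and very recently by Hamada and Iwata~\cite{HI26}. Geelen, Iwata and Murota~\cite{GIM03} extended the theory to linear delta-matroids. All of these algorithms calculate with the entries of the matrix. In the oracle model there is an approximation scheme of Lee, Sviridenko and Vondr\'ak~\cite{LSV13}, and there are exact results under special hypotheses, such as that of Makai, Pap and Szab\'o~\cite{MPS07}, which excludes certain double circuits.

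The two classical results leave a gap. Is the problem tractable because a matrix is \emph{given}, or merely because one \emph{exists}? One cannot expect to recover the matrix from the oracle. The uniform matroid of rank $r$ on $2r$ elements is representable over the reals, and so is each matroid obtained from it by making a single $r$-set dependent, yet exponentially many queries are needed to tell them apart. The distinction also matters for explicitly defined matroids, since many are known to be linear only through a choice of generic vectors. For hypergraphic matroids and the generic rigidity matroid of the plane, for example, random substitution~\cite{L79} gives a randomized algorithm and Makai~\cite{Mak05} has obtained a min-max formula, but we know of no earlier deterministic polynomial-time algorithm.

We show that existence is enough. Our algorithm asks only whether sets are bases. It performs no field operations and need not be told the field. We are not aware of any earlier polynomial bound on the number of queries for this problem, even with randomization.

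Our attention then turns to orientations of graphs. An orientation is \emph{$T$-odd} if $T$ is its set of vertices of odd in-degree. Finding a $T$-odd orientation is a matter of linear algebra over $\FF_2$, and a theorem of Nash-Williams~\cite{NW60} tells us when there is a $k$-edge-connected orientation. When can both conditions be met at once? Frank, Jord\'an and Szigeti~\cite{FJS01} answered this for connectivity \emph{from a root}, and their theorem was generalized in~\cite{KS09} and~\cite{MPS07}. Frank and Kir\'aly~\cite{FK02} characterized the graphs that have a $k$-edge-connected $T$-odd orientation for \emph{every} set $T$ of the right parity. The question for a single given set $T$ remained open, even for strongly connected orientations, and is recorded in the Egres collection~\cite{Egres}. We prove that the in-degree vectors of $k$-edge-connected orientations come from a matroid that is representable over the reals. The proof makes repeated generic choices and yields no explicit matrix. But the bases can be recognized by flow computations, so our algorithm solves the problem for all $k$.

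Several ingredients have a history. Keeping a list of near-solutions and measuring progress by a dimension is already a feature of Lov\'asz's algorithm~\cite{L81}, and our final dimension count plays the part of the dual certificates in~\cite{GS86} and~\cite{GIM03}. The description of delta-matroids by isotropic subspaces goes back to Bouchet~\cite{B88}; see also Oum~\cite{Oum12}. The generic hyperplane sections of Section~\ref{sec:orientations} are the geometric Dilworth truncations of Lov\'asz~\cite{L77} and Mason~\cite{Mas77}, and using them in dual pairs is parallel to the bi-truncation of Frank and Tardos~\cite{FT88}. What is new is a way of learning from the oracle alone that two subspaces are equal, or that a vector lies outside the span of a list.

\subsection{Outline of the paper}

Section~\ref{sec:notation} fixes terminology and describes the subspace that is associated with an alternating matrix. For background on matroids and orientations the reader may consult~\cite{Sch03}.

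Section~\ref{sec:elementary} collects the facts that we need about this subspace. Subsection~\ref{ssec:walks} deals with exchanges and Subsection~\ref{ssec:minors} with minors. In Subsection~\ref{ssec:compare} we prove Lemma~\ref{lem:compare}, which allows us to establish that two minors are equal as subspaces without seeing either of them.

In Section~\ref{sec:algorithm} we give the algorithm. Its main part is the recursive procedure of Proposition~\ref{prop:main}. From this we deduce our main result, Theorem~\ref{thm:main}, and its consequences for matroids (Corollaries~\ref{cor:matroid} and~\ref{cor:count}).

In Section~\ref{sec:orientations} we show that $k$-edge-connected orientations give rise to a representable matroid (Proposition~\ref{prop:linear}) and solve the orientation problem (Theorem~\ref{thm:orient}).

Section~\ref{sec:open} lists some questions that we have not been able to answer.

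\section{Notation and terminology}\label{sec:notation}

Throughout, $V$ is a set of $n$ elements and $\FF$ is a field. Symmetric difference is denoted by $\sd$, and we write $X\sd x$ for $X\sd\{x\}$ and $X+x$ for $X\cup\{x\}$. The complement of $X$ in the ground set is $\bar X$.

The set $V$ is partitioned into \emph{blocks}, which may have any size. A block is \emph{odd} for $X\subseteq V$ if it contains an odd number of elements of $X$, and $\odd(X)$ is the set of such blocks. We call $X$ \emph{even} if $\odd(X)=\emptyset$.

A matrix is \emph{alternating} if it is skew-symmetric with zero diagonal. Let $A$ be an alternating matrix over $\FF$ indexed by $V$, and let $S\subseteq V$. The \emph{linear delta-matroid} defined by $A$ and $S$ has as its \emph{feasible sets} those $F\subseteq V$ for which
$$\Pf A[F\sd S]\neq 0.$$
Here $A[X]$ is the principal submatrix indexed by $X$. Its Pfaffian is $1$ if $X$ is empty and $0$ if $|X|$ is odd, and in all cases it is non-zero exactly when $A[X]$ is non-singular. The bases of a representable matroid are an example: if the matroid is represented by $(I\mid J)$, let $S$ index the columns of the identity matrix $I$ and take
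$$A=\begin{pmatrix}0&J\\-J^{\top}&0\end{pmatrix}.$$

It is convenient to have a description in which no set $S$ is singled out. A \emph{vector on $V$} is an element $w$ of $\FF^{V\times\{0,1\}}$, so it has two coordinates at each $x\in V$. Its \emph{support} $\supp(w)$ is the set of $x$ at which they are not both zero. Its restriction to $Y\subseteq V$ is a vector $w|_Y$ on $Y$. Each set $X\subseteq V$ selects one coordinate at each element, and we define $w^X\in\FF^V$ by
$$w^X(x)=\begin{cases}w(x,1)&\text{if }x\in X,\\ w(x,0)&\text{if }x\notin X.\end{cases}$$
Consider the quadratic form $q(w)=\sum_x w(x,0)w(x,1)$. Whatever the choice of $X$, its bilinear form is
\begin{equation}\label{eq:form}
q(v+w)-q(v)-q(w)=\sum_{x\in V}\big(v^X(x)w^{\bar X}(x)+v^{\bar X}(x)w^X(x)\big).
\end{equation}

\begin{dfn}
A \emph{Lagrangian} on $V$ is a space $\Lambda$ of vectors on $V$, of dimension $|V|$, on which $q$ vanishes. A set $X\subseteq V$ is \emph{feasible} in $\Lambda$ if the space $\{w\in\Lambda:w^X=0\}$ is zero, and \emph{critical} if this space has dimension one. In the second case we fix a generator $w_X$, call it the \emph{vector of $X$}, and put $\supp(X)=\supp(w_X)$. An even critical set is called a \emph{witness}.
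\end{dfn}

The form~\eqref{eq:form} vanishes on any two vectors of a Lagrangian. The scaling of $w_X$ will never matter.

The two uses of the word feasible agree. Given $A$ and $S$, the space $\Lambda=\{w:w^{\bar S}=Aw^S\}$ is a Lagrangian. For $w\in\Lambda$ and $u=w^S$, the equation $w^F=0$ says that $u$ vanishes outside $F\sd S$ and $Au$ vanishes on $F\sd S$. It has a non-zero solution if and only if $A[F\sd S]$ is singular. We remark that for a critical set $G$ the coordinates $w_G^{\bar G}(y)$ are, up to signs and a common factor, the Pfaffians $\Pf A[G\sd y\sd S]$, although we shall not need this formula.

Our algorithms know the blocks and have an \emph{oracle} that says whether a given set is feasible. They handle only subsets of $V$; vectors occur only in the proofs. All algorithms are deterministic, and an oracle query counts as one step.

\section{Elementary results on feasible and critical sets}\label{sec:elementary}

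In this section $\Lambda$ is any Lagrangian on a set $V$ that is partitioned into blocks.

\subsection{Exchanges and walks}\label{ssec:walks}

\begin{lem}\label{lem:exchange}
Let $F$ be feasible and let $G$ be critical.
\begin{enumerate}[(i)]
\item For each $x\in V$ the set $F\sd x$ is critical and has $x$ in its support. The vectors of these $n$ sets form a basis of $\Lambda$.
\item The support of $G$ meets $G\sd F$.
\item The set $G\sd y$ is feasible if and only if $y\in\supp(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The map $w\mapsto w^F$ is an isomorphism from $\Lambda$ to $\FF^V$. Let $w$ correspond to the unit vector at $x$. Then $w^{\bar F}(x)=q(w)=0$, so $w^{F\sd x}=0$. Any $v\in\Lambda$ with $v^{F\sd x}=0$ has $v^F$ vanishing outside $x$ and is therefore a multiple of $w$.

(ii) Otherwise $w_G^F=w_G^G=0$, which is impossible since $F$ is feasible.

(iii) Necessity follows from (ii). Suppose that $y\in\supp(G)$, so that $w_G^{\bar G}(y)\neq0$, and let $v\in\Lambda$ satisfy $v^{G\sd y}=0$. Applying~\eqref{eq:form} to $v$ and $w_G$ with $X=G$ gives $v^G(y)w_G^{\bar G}(y)=0$. Hence $v^G=0$ and $v$ is a multiple of $w_G$. Since $v^{\bar G}(y)=0$, it follows that $v=0$.
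\end{proof}

By part (iii), the support of a critical set can be found with $n$ queries.

Let $G$ be critical, let $x\in\supp(G)$, and let $x'$ be another element of the block of $x$. Replacing $G$ by $G'=G\sd\{x,x'\}$ will be called a \emph{move}. By Lemma~\ref{lem:exchange} the set $G\sd x=G'\sd x'$ is feasible and $G'$ is critical. A move does not change the odd blocks.

\begin{lem}\label{lem:walk}
Let $G$ be critical and $F$ feasible. Let $Z$ be a union of blocks that contains every block in $\odd(G)\sd\odd(F)$. In polynomial time we can find a sequence of moves outside $Z$, possibly empty, that starts at $G$ and ends at a critical set whose support meets $Z$, the supports of all earlier sets in the sequence being disjoint from $Z$.
\end{lem}

\begin{proof}
Suppose that the support of the current set $G$ is disjoint from $Z$. By Lemma~\ref{lem:exchange}(ii) it contains some $x\in G\sd F$. The block of $x$ lies outside $Z$, so it meets $G\sd F$ in an even number of elements and contains a second such element $x'$. Move to $G\sd\{x,x'\}$. This reduces $|G\sd F|$ by two, so the process stops after at most $n/2$ moves.
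\end{proof}

We describe this as \emph{walking from $G$ towards $F$ until $Z$ is met}. The same argument gives the following fact, which will be used only in the analysis.

\begin{lem}\label{lem:even}
If $\Lambda$ has a witness, then for every even set $X$ there is a witness $G$ with $w_G^X=0$.
\end{lem}

\begin{proof}
Choose a witness $G$ with $|G\sd X|$ least. Every block meets $G\sd X$ in an even number of elements. If $\supp(G)$ met $G\sd X$, a move would give a witness closer to $X$. So it does not, and $w_G^X=w_G^G=0$.
\end{proof}

\subsection{Minors}\label{ssec:minors}

For $X,Y\subseteq V$ let
$$K(X,Y)=\{w\in\Lambda: w^X\text{ vanishes outside }Y\}.$$
For a feasible set $F$, the \emph{minor} of $\Lambda$ on $Y$ determined by $F$ is
$$\Lambda(F,Y)=\{w|_Y:w\in K(F,Y)\}.$$
For fixed $Y$ it depends only on $F\setminus Y$.

\begin{lem}\label{lem:minor}
Let $F$ be feasible and let $Y\subseteq V$.
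\begin{enumerate}[(i)]
\item The minor $\Lambda(F,Y)$ is a Lagrangian on $Y$. Each of its vectors $\sigma$ is the restriction of a unique vector $\ell_F(\sigma)\in K(F,Y)$, called the \emph{lift} of $\sigma$.
\item A set $X\subseteq Y$ is feasible, or critical, in $\Lambda(F,Y)$ if and only if $X\cup(F\setminus Y)$ is feasible, or critical, in $\Lambda$. In the critical case the vector of $X\cup(F\setminus Y)$ is $\ell_F(w_X)$.
\item If $G$ is critical in $\Lambda$ and $y\in\supp(G)\cap Y$, then $G\cap Y$ is critical in $\Lambda(G\sd y,Y)$, with vector $w_G|_Y$.
\item If $B$ is feasible in $\Lambda(F,Y)$ and $Z\subseteq Y$, then the minor of $\Lambda(F,Y)$ on $Z$ determined by $B$ is $\Lambda(B\cup(F\setminus Y),Z)$, and $\ell_{B\cup(F\setminus Y)}=\ell_F\circ\ell_B$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $w\mapsto w^F$ is an isomorphism, $K(F,Y)$ has dimension $|Y|$ and restriction to $Y$ is injective on it. For $w\in K(F,Y)$ the elements outside $Y$ contribute nothing to $q(w)$. This proves (i).

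Let $X,Z\subseteq Y$ and $w\in\Lambda$. Then $w^{X\cup(F\setminus Y)}$ vanishes outside $Z$ if and only if $w\in K(F,Y)$ and $(w|_Y)^X$ vanishes on $Y\setminus Z$. Taking $Z=\emptyset$ gives (ii), and taking $X=B$ gives (iv). Part (iii) is the case $F=G\sd y$ and $X=G\cap Y$ of (ii).
\end{proof}

By (ii), the oracle for $\Lambda$ also serves as an oracle for any minor whose determining set is known. The next lemma gives a condition under which a change of this set leaves the minor as it was.

\begin{lem}\label{lem:transport}
Let $G$ be a critical set whose support is disjoint from $Y$. Then for every $y\in\supp(G)$,
\begin{equation}\label{eq:transport}
\Lambda(G\sd y,Y)=\{w|_Y:w\in K(G,Y)\}.
\end{equation}
Moreover, if $\sigma$ belongs to this minor and $y,y'\in\supp(G)$, then $\ell_{G\sd y}(\sigma)-\ell_{G\sd y'}(\sigma)$ is a multiple of $w_G$.
\end{lem}

\begin{proof}
Let $v\in K(G\sd y,Y)$. Since $w_G$ is zero on $Y$, equation~\eqref{eq:form} with $X=G$ again gives $v^G(y)w_G^{\bar G}(y)=0$. Hence $v\in K(G,Y)$, and so
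$$K(G\sd y,Y)=\{v\in K(G,Y):v^{\bar G}(y)=0\}.$$
The vector $w_G$ lies in $K(G,Y)$ but not in this subspace. Therefore
$$K(G,Y)=K(G\sd y,Y)\oplus\FF w_G.$$
Restriction to $Y$ is injective on the first summand and zero on the second. Both assertions follow.
\end{proof}

\subsection{Comparing two minors}\label{ssec:compare}

\begin{dfn}
A \emph{link} is a feasible set with exactly two odd blocks, which are its \emph{ends}. Let $Y$ be a union of blocks. A \emph{$Y$-link} is a link with exactly one end in $Y$. A \emph{$Y$-shortcut} is either an even feasible set or a link with both ends in $Y$.
\end{dfn}

\begin{lem}\label{lem:compare}
Let $Y$ be a union of blocks, and suppose that for each block $j$ outside $Y$ we are given a $Y$-link $F_j$ that has $j$ as an end. Given two $Y$-links $F$ and $F'$, we can in polynomial time either find a $Y$-shortcut or correctly conclude that $\Lambda(F,Y)=\Lambda(F',Y)$.
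\end{lem}

\begin{proof}
Let $G=F\sd z$, where $z$ belongs to the end of $F$ outside $Y$, and obtain $G'$ from $F'$ in the same way. Each of $G$ and $G'$ is critical and has just one odd block, which lies in $Y$. We shall change them by moves, so this remains true.

At the start, and after each step, we compute both supports. If either contains an element $x\in Y$, then $G\sd x$ or $G'\sd x$ is a $Y$-shortcut and we stop. Assume that this never happens. Then~\eqref{eq:transport} associates a minor on $Y$ with $G$, and this minor depends only on $G\setminus Y$. Initially it is $\Lambda(F,Y)$. It is unchanged by a move, because the sets before and after the move each differ in one element from the same feasible set. Likewise the minor associated with $G'$ is always $\Lambda(F',Y)$. So it is enough to make
$$D=(G\sd G')\setminus Y$$
empty. Note that every block meets $D$ in an even number of elements.

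Choose a block $j$ that meets $D$, and keep this choice until $D$ changes. Apply the first of the following steps whose condition holds.
\begin{enumerate}[(a)]
\item There is an element $x\in\supp(G)\cap D$. Take another $x'\in D$ in its block and replace $G$ by $G\sd\{x,x'\}$. This removes $x$ and $x'$ from $D$.
\item There is an element $x\in\supp(G)\cap j$. Since (a) does not apply, $\supp(G)$ is disjoint from $G\sd G'$. Thus $w_G^{G'}=0$, and so $\supp(G')=\supp(G)$. Take distinct $x',x''\in D\cap j$; neither is equal to $x$. Replace $G$ by $G\sd\{x,x'\}$ and $G'$ by $G'\sd\{x,x''\}$. This removes $x'$ and $x''$ from $D$.
\item The support of $G$ is disjoint from $D\cup j$. Again $\supp(G')=\supp(G)$. By Lemma~\ref{lem:exchange}(ii) this support contains some $x\in G\sd F_j$. The block of $x$ is not $j$ and is not in $Y$, so it is odd for neither $G$ nor $F_j$. It therefore contains another $x'\in G\sd F_j$. Replace $G$ by $G\sd\{x,x'\}$ and $G'$ by $G'\sd\{x,x'\}$. This leaves $D$ unchanged and reduces $|G\sd F_j|$.
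\end{enumerate}
Step (c) is applied at most $n/2$ times in succession, and the other steps at most $n/2$ times altogether. Hence $D$ is empty after $O(n^2)$ steps.
\end{proof}

\section{Witnesses and the parity algorithm}\label{sec:algorithm}

\subsection{Probes}

Fix a Lagrangian $\Lambda$ on $V$. Let $C$ be a union of blocks and let $\Lambda_C$ be a minor of $\Lambda$ on $C$. We write $W(\Lambda_C)$ for the span of the vectors of all witnesses of $\Lambda_C$. There may be exponentially many witnesses, but at most $|C|$ of them suffice to span this space. The difficulty is that the oracle does not tell us which vectors are linearly dependent. We shall detect independence by means of the following linear forms.

\begin{dfn}
A \emph{probe} for $\Lambda_C$ is a pair $(F,t)$, where $F$ is feasible in $\Lambda$, $\Lambda(F,C)=\Lambda_C$ and $t\in V\setminus C$. Its value at $\sigma\in\Lambda_C$ is $\ell_F(\sigma)^{\bar F}(t)$.
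\end{dfn}

Thus a probe is a linear form on $\Lambda_C$, and it is non-zero at $\sigma$ exactly when $t\in\supp(\ell_F(\sigma))$. By Lemmas~\ref{lem:exchange}(iii) and~\ref{lem:minor}(ii), for a critical set $G$ of $\Lambda_C$,
\begin{equation}\label{eq:probe}
(F,t)\text{ is non-zero at }w_G\iff\big(G\cup(F\setminus C)\big)\sd t\text{ is feasible in }\Lambda.
\end{equation}
This can be decided with one query. Using the basis in Lemma~\ref{lem:exchange}(i), we can also decide whether a probe is zero on the whole of $\Lambda_C$.

Given a list $\cP$ of witnesses, we say that a witness is \emph{new} if its vector is not in the span of $\{w_P:P\in\cP\}$.

\subsection{Finding a new witness}

\begin{prop}\label{prop:main}
Let $C$ be a non-empty union of blocks and let $\Lambda_C$ be a minor on $C$, specified by a feasible set of $\Lambda$. Suppose that we are given
\begin{enumerate}[(a)]
\item a list $\cP$ of at most $n$ witnesses of $\Lambda_C$, such that every block in $C$ meets the support of at least one of them, and
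\item a list $\Phi$ of at most $n-|C|$ probes for $\Lambda_C$, each of which vanishes at $w_P$ for all $P\in\cP$.
\end{enumerate}
Then in time polynomial in $n$ we can either find a new witness or correctly conclude that every probe in $\Phi$ vanishes on $W(\Lambda_C)$.
\end{prop}

\begin{proof}
The procedure divides $C$ into at least two classes and then calls itself once for each class. By (b), any witness at whose vector a probe in $\Phi$ is non-zero is new.

If every probe in $\Phi$ is zero on $\Lambda_C$ then we are done. Otherwise fix a non-zero probe $(F,t)\in\Phi$. Interchanging the two coordinates at $t$ merely replaces each subset $X$ of $V$ by $X\sd t$, and has no effect on $\Lambda_C$. So for the duration of this call we may assume that $t\in F$. Let
$$N=\Lambda(F,C+t),$$
and take as the blocks of $N$ those in $C$ together with $\{t\}$. By Lemma~\ref{lem:minor}, every feasible set of $N$ that contains $t$ determines the minor $\Lambda_C$ on $C$. In particular $X\subseteq C$ is feasible, or critical, in $\Lambda_C$ if and only if $X+t$ is so in $N$. All links and shortcuts in this proof are taken in $N$.

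Suppose that $X$ is an even feasible set of $N$. Then $t\notin X$ and $X+t$ is critical in $N$. So $X$ is a witness of $\Lambda_C$, and by~\eqref{eq:probe} the probe $(F,t)$ is non-zero at $w_X$. \emph{Whenever we meet an even feasible set of $N$ we return it as a new witness and stop.}

\medskip

\noindent\textit{Step 1: the first links.}
For each block $j$ in $C$ choose $P\in\cP$ and $y\in\supp(P)\cap j$, and put $R_j=P\sd y$. This set is feasible in $\Lambda_C$ and its only odd block is $j$. Hence $R_j+t$ is a link with ends $j$ and $\{t\}$, and $R_j$ is critical in $N$.

Fix one block $j$. The vectors of the sets $R_j\sd x$ with $x\in C$ form a basis of $\Lambda_C$, so $(F,t)$ is non-zero at one of them. By~\eqref{eq:probe} the corresponding set $R_j\sd x$ is feasible in $N$. Unless it is even, it is a link with both ends in $C$.

We maintain a graph $\Gamma$ whose vertices are the blocks in $C$, and for each edge we store a link with the same ends. Initially its only edge is given by the link just found.

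\medskip

\noindent\textit{Step 2: the classes.}
Suppose that $ij$ is an edge of $\Gamma$ and that a third vertex $h$ is adjacent to neither $i$ nor $j$. Walk in $N$ from $R_h$ towards the link stored for $ij$ until $h\cup i\cup j$ is met. We obtain a critical set $G$ with $\odd(G)=\{h\}$ and an element $x\in\supp(G)\cap(h\cup i\cup j)$. The feasible set $G\sd x$ is either even or a link joining $h$ to $i$ or $j$. In the second case add this edge to $\Gamma$.

When no such triple remains, $\Gamma$ is a complete multipartite graph with $m\geq2$ parts. The union of the blocks in a part will be called a \emph{class}. Each class $Y$ satisfies the hypothesis of Lemma~\ref{lem:compare} in $N$, by the stored links and the links $R_j+t$.

Steps 4, 5 and 6 may produce a $Y$-shortcut for some class $Y$. If it is even we stop, as agreed. Otherwise its ends are non-adjacent in $\Gamma$; we add this edge and go back to the beginning of Step 2. This happens fewer than $n^2$ times.

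\medskip

\noindent\textit{Step 3: ordering the classes.}
This step takes place in $\Lambda_C$. Choose $G_1\in\cP$ and a class $Y_1$ that meets its support. Suppose that $Y_1,\ldots,Y_{a-1}$ have been chosen, where $2\leq a\leq m$, and let $Z$ be the union of the remaining classes. Take a block $j$ in $Z$ and walk from $G_1$ towards $R_j$ until $Z$ is met. Let $G_a$ be the resulting witness and let $Y_a\subseteq Z$ be a class that meets its support. Then
\begin{equation}\label{eq:triangular}
G_a\text{ agrees with }G_1\text{ on }Y_a\cup\cdots\cup Y_m.
\end{equation}
For each $a$ choose $y_a\in\supp(G_a)\cap Y_a$, and put
$$B_a=G_a\sd y_a,\qquad \Lambda_a=\Lambda_C(B_a,Y_a)=N(B_a+t,Y_a).$$
The set $B_a+t$ is a $Y_a$-link, and $B_a$ is critical in $N$.

\medskip

\noindent\textit{Step 4: joining two classes.}
For each ordered pair $a\neq b$, take a stored link with one end in $Y_a$ and the other in $Y_b$. Walk in $N$ from $B_a$ towards this link until $Y_a\cup Y_b$ is met, and call the resulting critical set $H_{ab}$. Its only odd block lies in $Y_a$. If its support contains some $x\in Y_a$, then $H_{ab}\sd x$ is a $Y_a$-shortcut. Otherwise choose $z\in\supp(H_{ab})\cap Y_b$ and put $F_{ab}=H_{ab}\sd z$. This is a link with one end in $Y_a$ and one in $Y_b$.

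In this case every critical set of the walk has support disjoint from $Y_a$. Consider the sequence of feasible sets that begins with $B_a+t$, continues with the intermediate feasible set of each move, and ends with $F_{ab}$. Two consecutive terms have the form $G\sd y$ and $G\sd y'$ for a critical set $G$ of the walk. By Lemma~\ref{lem:transport},
\begin{equation}\label{eq:same}
N(F_{ab},Y_a)=\Lambda_a,
\end{equation}
and the two lifts $\ell_{B_a+t}(\sigma)$ and $\ell_{F_{ab}}(\sigma)$ of any $\sigma\in\Lambda_a$ differ by a linear combination of the vectors of these critical sets. All of those vectors except the last are zero on $Y_b$. Also $\ell_{B_a+t}(\sigma)$ restricts to $\ell_{B_a}(\sigma)$ on $C$, by Lemma~\ref{lem:minor}(iv). Hence
\begin{equation}\label{eq:difference}
\ell_{B_a}(\sigma)|_{Y_b}-\ell_{F_{ab}}(\sigma)|_{Y_b}\in\FF\,w_{H_{ab}}|_{Y_b}\qquad\text{for all }\sigma\in\Lambda_a.
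\end{equation}

\medskip

\noindent\textit{Step 5: witnesses for the classes.}
For each $b$, use Lemma~\ref{lem:compare} to compare $B_b+t$ with the following $Y_b$-links:
\begin{itemize}
\item the link $F_{ab}$, for each $a\neq b$;
\item the link $(P\sd y)+t$, for each $P\in\cP$ whose support meets $Y_b$, where $y$ is one chosen element of $\supp(P)\cap Y_b$.
\end{itemize}
If no shortcut is found, all of these links determine the minor $\Lambda_b$ on $Y_b$. By Lemma~\ref{lem:minor}(iii) the even set $H_{ab}\cap Y_b$ is then a witness of $\Lambda_b$, and
\begin{equation}\label{eq:H}
w_{H_{ab}}|_{Y_b}\in W(\Lambda_b).
\end{equation}
In the same way, if $P\in\cP$ and $\supp(P)$ meets $Y_b$, then $P\cap Y_b$ is a witness of $\Lambda_b$ with vector $w_P|_{Y_b}$. Let $\cP_b$ be the list of these sets $P\cap Y_b$. It satisfies (a) for $\Lambda_b$, and the span of its vectors is the restriction to $Y_b$ of the span of $\{w_P:P\in\cP\}$.

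\medskip

\noindent\textit{Step 6: probes for the classes.}
For each $a$ we form a list $\Phi_a$ of probes for $\Lambda_a$, of two kinds.
\begin{itemize}
\item For each $(F',t')\in\Phi$ take the \emph{inherited} probe $(B_a\cup(F'\setminus C),\,t')$. Its value at $\sigma$ is the value of $(F',t')$ at $\ell_{B_a}(\sigma)$.
\item For each $b\neq a$ and $y\in Y_b$ take the \emph{cross} probe $(F_{ab}\cup(F\setminus(C+t)),\,y)$. It is non-zero at $\sigma$ exactly when $y\in\supp(\ell_{F_{ab}}(\sigma))$.
\end{itemize}
These are probes for $\Lambda_a$, with the stated values, by Lemma~\ref{lem:minor}(iv) and~\eqref{eq:same}. There are at most $(n-|C|)+(|C|-|Y_a|)=n-|Y_a|$ of them.

Test each of them at $w_Q$ for each $Q\in\cP_a$. If an inherited probe is non-zero, then $Q\cup(B_a\setminus Y_a)$ is a witness of $\Lambda_C$ at whose vector a probe in $\Phi$ is non-zero; we return it and stop. If the cross probe for $y\in Y_b$ is non-zero, then $(Q\cup(F_{ab}\setminus Y_a))\sd y$ is feasible in $N$. The set $Q\cup(F_{ab}\setminus Y_a)$ has just one odd block, which lies in $Y_b$, so we have found a $Y_b$-shortcut. If neither happens, $\cP_a$ and $\Phi_a$ satisfy (b).

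\medskip

\noindent\textit{Step 7: recursion.}
Apply the procedure to $\Lambda_a$, $\cP_a$ and $\Phi_a$ for each $a$. If some call returns a new witness $Q$ of $\Lambda_a$, return $Q\cup(B_a\setminus Y_a)$. This is a witness of $\Lambda_C$ whose vector restricts to $w_Q$ on $Y_a$, so it is new by the last sentence of Step 5. If no call returns a witness, conclude that every probe in $\Phi$ vanishes on $W(\Lambda_C)$.

\medskip

Apart from the recursive calls, all of this takes polynomial time. Step 7 is reached at most once in each call, and then the classes partition $C$ into at least two non-empty sets. So there are fewer than $2n$ calls altogether.

It remains to justify the conclusion drawn in Step 7. Write $W_a=W(\Lambda_a)$. By induction on $|C|$, every probe in $\Phi_a$ vanishes on $W_a$. Since the classes partition $C$, we may regard $W_1\oplus\cdots\oplus W_m$ as a space of vectors on $C$. Let
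$$L=\ell_{B_1}(W_1)+\cdots+\ell_{B_m}(W_m)\subseteq\Lambda_C.$$
The inherited probes vanish on the spaces $W_a$, so every probe in $\Phi$ vanishes on $L$. We shall show that $L$ contains the vector of every witness of $\Lambda_C$.

\medskip

{\sc Claim 1.} $L\subseteq W_1\oplus\cdots\oplus W_m$.

\medskip

\textit{Proof of Claim 1.} Let $\sigma\in W_a$. The restriction of $\ell_{B_a}(\sigma)$ to $Y_a$ is $\sigma$. Let $b\neq a$. All cross probes vanish at $\sigma$, so $\ell_{F_{ab}}(\sigma)|_{Y_b}=0$. By~\eqref{eq:difference} and~\eqref{eq:H}, the restriction of $\ell_{B_a}(\sigma)$ to $Y_b$ lies in $W_b$. \hspace*{\fill}$\Box$

\medskip

{\sc Claim 2.} $\dim L\geq 1+\sum_{a=1}^m(\dim W_a-1)$.

\medskip

\textit{Proof of Claim 2.} Consider the linear map $\pi:L\to\FF^C$ given by $\pi(w)=w^{G_1}$. Let $\sigma\in W_a$. By~\eqref{eq:triangular} the sets $B_a$ and $G_1$ agree on $Y_{a+1}\cup\cdots\cup Y_m$, so $\pi(\ell_{B_a}(\sigma))$ vanishes there. On $Y_a$ it equals $\sigma^{G_1\cap Y_a}$. By~\eqref{eq:triangular} and Lemma~\ref{lem:minor}(iii), the set $G_1\cap Y_a=G_a\cap Y_a$ is a witness of $\Lambda_a$. Hence the map $\sigma\mapsto\sigma^{G_1\cap Y_a}$ has rank $\dim W_a-1$ on $W_a$. This block triangular form shows that $\pi$ has rank at least $\sum_a(\dim W_a-1)$. Finally $w_{G_1}$ is the lift under $\ell_{B_1}$ of the vector of the witness $G_1\cap Y_1$. So it is a non-zero vector of $L$ in the kernel of $\pi$. \hspace*{\fill}$\Box$

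\medskip

Now let $G$ be any witness of $\Lambda_C$. Each $\Lambda_a$ has a witness, so Lemma~\ref{lem:even} gives a non-zero $\sigma_a\in W_a$ with $\sigma_a^{G\cap Y_a}=0$. These vectors span an $m$-dimensional subspace of $W_1\oplus\cdots\oplus W_m$, all of whose members satisfy $w^G=0$. By the two claims, $L$ is a subspace of codimension at most $m-1$ in the same space. Hence there is a non-zero $w\in L$ with $w^G=0$. Since $L\subseteq\Lambda_C$ and $G$ is critical, $w$ is a multiple of $w_G$. Therefore $w_G\in L$, as required.
\end{proof}

\subsection{Complexity results for parity problems}

\begin{thm}\label{thm:main}
There is a deterministic polynomial-time algorithm for the following problem. Given a partition of $V$ into blocks, a feasibility oracle for a linear delta-matroid on $V$, and one feasible set, find a feasible set with the least possible number of odd blocks. The algorithm is given neither a representation nor the field.
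\end{thm}

\begin{proof}
Let $\Lambda$ be a Lagrangian with the given feasible sets, and let $F$ be the current feasible set. For each block $i\in\odd(F)$ we run the following search, which tries to reduce the number of odd blocks.

The search maintains a union of blocks $C$ that contains $i$ but no other block of $\odd(F)$. It also maintains a list of critical sets of $\Lambda$ with linearly independent vectors. Each listed set agrees with $F$ outside $C$ and has no odd block in $C$, and every block in $C$ meets the support of a listed set. Initially $C=i$ and the list consists of $F\sd x$ for some $x\in i$.

Suppose that the support of a listed set $G$ contains an element $t\notin C$. If the block of $t$ is odd for $F$, then $G\sd t$ is a feasible set with two fewer odd blocks than $F$, and the search \emph{succeeds}. Otherwise we add the block of $t$ to $C$, which preserves the conditions above.

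Suppose instead that all the supports lie in $C$. By Lemma~\ref{lem:minor}(ii) the sets $G\cap C$, for $G$ in the list, are witnesses of $\Lambda(F,C)$, and the probes $(F,t)$ with $t\notin C$ vanish at their vectors. Apply Proposition~\ref{prop:main}. If it returns a new witness $Q$, append $Q\cup(F\setminus C)$ to the list. The vectors remain independent, because the restriction to $C$ of the added vector is not spanned by the restrictions of the others. If it returns no witness, the search \emph{fails}.

The set $C$ and the list each grow at most $n$ times, so a search takes polynomial time. When a search succeeds we replace $F$ and begin again, which happens at most $n/2$ times. When the searches from all odd blocks fail we return $F$. It remains to show that $F$ is then optimal.

Suppose that it is not. Among the feasible sets with fewer odd blocks than $F$, choose $F^*$ with $|\odd(F^*)\setminus\odd(F)|$ least. We claim that $\odd(F^*)\subseteq\odd(F)$. If not, take $z$ in a block of $\odd(F^*)\setminus\odd(F)$ and put $G=F^*\sd z$. Walk from $G$ towards $F$ until the union of the blocks in $\odd(G)\sd\odd(F)$ is met. This yields a feasible set whose set of odd blocks is $\odd(G)\sd\{j\}$ for some $j\in\odd(G)\sd\odd(F)$. It has no more odd blocks than $F^*$, and fewer of them lie outside $\odd(F)$. This contradicts the choice of $F^*$.

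Now take $i\in\odd(F)\setminus\odd(F^*)$, and let $C$ be the set at which the search from $i$ failed. For $x\in i$, every block in $\odd(F\sd x)\sd\odd(F^*)$ belongs to $\odd(F)\setminus\{i\}$ and so lies outside $C$. Walk from $F\sd x$ towards $F^*$ until $V\setminus C$ is met. We obtain a critical set $G$ that agrees with $F$ outside $C$, has no odd block in $C$, and has an element $t\notin C$ in its support. Then $G\cap C$ is a witness of $\Lambda(F,C)$ at whose vector the probe $(F,t)$ is non-zero. This contradicts the conclusion given by Proposition~\ref{prop:main} when the search failed.
\end{proof}

Other parities can be prescribed. Let $X$ contain one element from each block that we wish to be odd. The sets $F\sd X$, with $F$ feasible, are the feasible sets of the linear delta-matroid defined by $A$ and $S\sd X$. Applying Theorem~\ref{thm:main} to it minimizes the number of blocks that have the wrong parity.

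\begin{cor}\label{cor:matroid}
Let $M$ be a matroid that is representable over some field and is given by an independence oracle, and let its elements be partitioned into pairs. A largest independent union of pairs can be found in deterministic polynomial time.
\end{cor}

\begin{proof}
Find a base greedily, and let $r$ be its size. The bases are the feasible sets of a linear delta-matroid, and we take the pairs as blocks. A base $B$ contains exactly $(r-|\odd(B)|)/2$ pairs, and every independent union of pairs extends to a base. So the pairs contained in the base given by Theorem~\ref{thm:main} form an optimal solution.
\end{proof}

Fix integers $d\geq2$, $k\geq1$ and $0\leq l\leq dk-1$. In the \emph{$(k,l)$-count matroid} of a $d$-uniform hypergraph, a set of hyperedges is independent if each of its non-empty subsets $I$ satisfies $|I|\leq k\,|\bigcup I|-l$. This matroid is representable over the reals, and independence can be tested in deterministic polynomial time; see Streinu and Theran~\cite{ST11,ST09}. Taking $k=l=1$ gives the hypergraphic matroid, and taking $d=k=2$ and $l=3$ gives the generic rigidity matroid of the plane.

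\begin{cor}\label{cor:count}
The parity problem for the $(k,l)$-count matroid of a $d$-uniform hypergraph can be solved in deterministic polynomial time.
\end{cor}

\section{Orientations of graphs with parity constraints}\label{sec:orientations}

From now on $G=(U,E)$ is a graph with at least two vertices. It may have parallel edges but has no loops. An orientation of $G$ is \emph{$k$-edge-connected} if at least $k$ arcs enter each non-empty proper subset of $U$. For $k=1$ this is strong connectivity.

\subsection{Linear sets of in-degree vectors}

Let $V$ be the set of incidences $(u,e)$ with $u\in e\in E$, and let the block $V_u$ consist of the incidences at $u$. The \emph{profile} of $X\subseteq V$ is the vector $(|X\cap V_u|:u\in U)$. The profile of $V$ itself is the degree vector $d$. We write $\chi_u$ for the unit vector at $u$.

\begin{dfn}
A non-empty set $P$ of integer vectors $p$ with $0\leq p\leq d$ is \emph{linear} if the subsets of $V$ whose profiles lie in $P$ are the bases of a matroid that is representable over $\mathbb{R}$.
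\end{dfn}

Let $R$ be a finite-dimensional real vector space with a subspace $R_u$ for each $u\in U$. We say that this arrangement \emph{admits} a non-negative integer vector $p$ if a basis of $R$ can be formed by taking $p(u)$ vectors from $R_u$ for each $u$. Below, a \emph{generic} choice is one that avoids the zeros of finitely many non-zero real polynomials.

\begin{lem}\label{lem:arrangement}
A non-empty set $P$ of integer vectors between $0$ and $d$ is linear if and only if it is the set of vectors admitted by some arrangement.
\end{lem}

\begin{proof}
Suppose that $P$ is linear and take a representation of the matroid. Let $R$ be the span of all its vectors and $R_u$ the span of those indexed by $V_u$. Every $p\in P$ is admitted. Conversely, if $p$ is admitted then by multilinearity of the determinant the matroid has a base with profile $p$.

Suppose now that $P$ is the set admitted by an arrangement. Assign a vector of $R_u$ to each element of $V_u$. A set whose profile is not in $P$ never gives a basis of $R$. For a set whose profile is in $P$, the determinant is a non-zero polynomial in the assigned vectors. So a generic assignment gives the required representation.
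\end{proof}

For $P\subseteq\mathbb{Z}^U$ define
$$d-P=\{d-p:p\in P\},\qquad \partial P=\{p\in\mathbb{Z}^U:p+\chi_u\in P\text{ for all }u\in U\}.$$
The second assertion of the next lemma is a form of the theorem on Dilworth truncation in~\cite{L77,Mas77}. We give a direct proof.

\begin{lem}\label{lem:operations}
If $P$ is linear then so is $d-P$. If in addition $\partial P$ is non-empty, then $\partial P$ is linear.
\end{lem}

\begin{proof}
The set $d-P$ corresponds to the dual matroid, which is also representable over $\mathbb{R}$.

Since $|U|\geq2$, each coordinate of a vector in $\partial P$ is equal to the same coordinate of some vector in $P$. So the vectors of $\partial P$ lie between $0$ and $d$. Take an arrangement for $P$, and let $r=\dim R$. As $\partial P$ is non-empty, no $R_u$ is zero. For a linear form $h$ on $R$ that is non-zero on each $R_u$, consider the arrangement of the subspaces $R_u\cap\ker h$ in $\ker h$. If it admits $p$, then adding a vector of $R_u\setminus\ker h$ to the corresponding basis shows that $p+\chi_u\in P$. So $p\in\partial P$.

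Conversely, let $p\in\partial P$. Choose generic vectors $s_1,\ldots,s_{r-1}$, with $s_i\in R_{u(i)}$ and each $u$ occurring $p(u)$ times among the $u(i)$, together with generic vectors $a_u\in R_u$. Since $p+\chi_u\in P$, the vectors $s_1,\ldots,s_{r-1},a_u$ form a basis of $R$ for every $u$. Put
$$s_i(h)=h(a_{u(i)})\,s_i-h(s_i)\,a_{u(i)}\in R_{u(i)}\cap\ker h.$$
If $h$ is a non-zero form that vanishes on $s_1,\ldots,s_{r-1}$, then each $s_i(h)$ is a non-zero multiple of $s_i$, and so these vectors are independent. They depend polynomially on $h$, so they are independent for generic $h$. They then form a basis of $\ker h$, which shows that $p$ is admitted. As $\partial P$ is finite, a single generic $h$ serves for all $p\in\partial P$. Lemma~\ref{lem:arrangement} completes the proof.
\end{proof}

Let $P_k$ be the set of in-degree vectors of the $k$-edge-connected orientations of $G$. For $X\subseteq U$ let $i(X)$ be the number of edges with both ends in $X$, and write $p(X)=\sum_{u\in X}p(u)$. By a theorem of Hakimi~\cite{Hak65}, an integer vector $p$ is the in-degree vector of an orientation if and only if $p(U)=|E|$ and $p(X)\geq i(X)$ for all $X$. In any such orientation exactly $p(X)-i(X)$ arcs enter $X$. Hence, for $k\geq0$,
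\begin{equation}\label{eq:Pk}
P_k=\{p\in\mathbb{Z}^U: p(U)=|E|,\ p(X)\geq i(X)+k\text{ for }\emptyset\neq X\subsetneq U\}.
\end{equation}

\begin{prop}\label{prop:linear}
If $P_k$ is non-empty then it is linear.
\end{prop}

\begin{proof}
We use induction on $k$. For $k=0$ take $R=\mathbb{R}^E$, and let $R_u$ be spanned by the unit vectors of the edges at $u$. By multilinearity, $p$ is admitted if and only if each edge can be assigned to one of its ends so that every vertex $u$ receives $p(u)$ edges. This says that $p\in P_0$.

Suppose that $P_{k+1}$ is non-empty. Then so is $P_k$, which is therefore linear. It follows from~\eqref{eq:Pk} that
$$P_{k+1}=\{p\in\mathbb{Z}^U:p+\chi_u-\chi_v\in P_k\text{ for all }u,v\in U\}.$$
Indeed, adding $\chi_u-\chi_v$ lowers $p(X)$ by at most one, and for each non-empty proper subset $X$ some choice of $u$ and $v$ does lower it. Thus $p\in P_{k+1}$ if and only if $p-\chi_v\in\partial P_k$ for all $v$. In other words,
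$$P_{k+1}=d-\partial(d-\partial P_k).$$
Since $P_{k+1}$ is non-empty, so are $\partial P_k$ and $\partial(d-\partial P_k)$. The result follows from Lemma~\ref{lem:operations}.
\end{proof}

\subsection{Finding an orientation}

\begin{thm}\label{thm:orient}
Given a graph $G=(U,E)$, a set $T\subseteq U$ and an integer $k\geq1$, one can decide in deterministic polynomial time whether $G$ has a $k$-edge-connected $T$-odd orientation, and find one if it does. More generally, if $G$ has any $k$-edge-connected orientation, then one can find such an orientation for which the set $O$ of vertices of odd in-degree minimizes $|O\sd T|$.
\end{thm}

\begin{proof}
A graph has a $k$-edge-connected orientation if and only if it is $2k$-edge-connected~\cite{NW60}, and such an orientation can be found in polynomial time; see~\cite[Chapter 61]{Sch03}. So we may assume that one is at hand.

By Proposition~\ref{prop:linear}, the subsets of $V$ whose profiles lie in $P_k$ are the bases of a representable matroid on $2|E|$ elements. The heads of the arcs of our orientation form a base. To test whether a set with profile $p$ is a base, look for an orientation with in-degree vector $p$, which is a bipartite matching problem. If there is one, test it for $k$-edge-connectivity by maximum flow computations. The outcome does not depend on which orientation was found, since the number of arcs entering a set $X$ is always $p(X)-i(X)$.

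We therefore have an oracle that runs in polynomial time. Apply Theorem~\ref{thm:main}, and the remark following it, with the blocks $V_u$ for $u\in T$ prescribed to be odd and the others even. Any orientation whose in-degree vector is the profile of the resulting base is $k$-edge-connected and minimizes $|O\sd T|$.
\end{proof}

\section{Some open problems}\label{sec:open}

Theorem~\ref{thm:orient} places the orientation problem in $\mathsf{NP}\cap\mathsf{co}\text{-}\mathsf{NP}$, but the certificate that it gives for a negative answer is a run of the algorithm. For rooted connectivity there is instead a condition in terms of partitions of the vertex set~\cite{FJS01}.

\begin{problem}
Find a min-max formula, stated in terms of the graph, for the least value of $|O\sd T|$ in Theorem~\ref{thm:orient}.
\end{problem}

Dress and Lov\'asz~\cite{DL87} extended the min-max theorem for matroid parity to algebraic matroids. Our algorithm can be run on any matroid, but the dimension arguments of Section~\ref{sec:algorithm} depend on a linear representation.

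\begin{problem}
Does Corollary~\ref{cor:matroid} hold for all algebraic matroids?
\end{problem}

Iwata and Kobayashi~\cite{IK22} solved the weighted parity problem in polynomial time for a matroid that is given by a matrix.

\begin{problem}
Can an independent union of pairs of maximum weight be found exactly in polynomial time when the matroid is representable but is given only by an independence oracle?
\end{problem}

\end{document}
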